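\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ms}[1]{\mathscr #1}
\newcommand{\mf}[1]{\mathfrak #1}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\ms O}
\newcommand{\kb}{\overline k}
\newcommand{\eps}{\varepsilon}
\newcommand{\shom}{\ms H\!om}
\newcommand{\send}{\ms E\!nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}

\newtheorem{lem}{Lemma}[subsubsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
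\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{hyp}[lem]{Hypothesis}
\newtheorem{situation}[lem]{Situation}
\newtheorem{para}[lem]{}

\title{Rational points on moduli of twisted bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the lower bound predicted by Batyrev and Manin for moduli spaces
of twisted vector bundles with fixed determinant on a curve over a number
field, in every rank and degree. If such a space has one stable rational
point, then it has $\gg B^{1-\eps}$ rational points of anticanonical
height at most $B$ outside any thin set. In particular, every smooth
intersection of two quadrics in $\P^5$ with a rational point has
$\gg B^{2-\eps}$ rational points of height at most $B$, outside any thin
set and subject to any finite set of local conditions. The main tool is a
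non-divergence result for a lattice multiplied by random ideals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Fano variety with a dense set of points over a number field $k$ is
expected to have $B^{1+o(1)}$ rational points of anticanonical height at
most $B$, once an accumulating thin set has been removed
\cite{batyrev-manin,peyre}. The lower bound is already difficult when the
Picard rank is 1. There is then no fibration to sum over, and a fixed
unirational parametrization usually reaches only $B^\theta$ points for
some $\theta<1$.

A basic example is a smooth intersection $X$ of two quadrics. The circle
method gives an asymptotic formula when there are enough variables: over
$\Q$ one needs 13 by Birch \cite{birch}, 11 by Munshi \cite{munshi}, and
10 by Li, Rydin Myerson and Vishe \cite{lmv}; see \cite{molla} for other
number fields. Lower bounds of the expected order for surfaces with a
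conic bundle were obtained by Frei, Loughran and Sofos \cite{fls}. For a
threefold $X\subset\P^5$ the prediction is $B^{2+o(1)}$ points of ordinary
height at most $B$. A rational line on $X$ already carries that many, and
rational curves give lower bounds of this kind after extending the field
\cite{manin}. But the points on rational lines form a thin set, and $X$
contains such a line only when it is $k$-rational \cite{benoist-wittenberg}.
We prove the predicted lower bound in all cases.

\begin{theorem}
Let $X\subset\P^5_k$ be a smooth complete intersection of two quadrics
over a number field, with $X(k)\neq\emptyset$. Let $Z\subset X(k)$ be
thin, let $S$ be a finite set of places, and let
$U\subset\prod_{v\in S}X(k_v)$ be open and non-empty. For every $\eps>0$
and all large $B$,
$$\#\{x\in(X(k)\setminus Z)\cap U: H(x)\leq B\}\gg B^{2-\eps}.$$
\end{theorem}

Over $\kb$, the threefold $X$ is a moduli space of rank 2 bundles on a
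curve of genus 2 \cite{newstead,narasimhan-ramanan}. Over $k$ it
parametrizes bundles twisted by a Brauer class, a point of view developed
in \cite{iyer-parimala,ggl}. The theorem is a special case of one about
the moduli spaces of twisted sheaves constructed by Lieblich
\cite{lieblich}.

\begin{theorem}
Let $C$ be a smooth projective geometrically connected curve of genus at
least 2 over a number field $k$. Let $M$ be the moduli space of
semistable twisted sheaves of rank $r\geq2$ and fixed determinant on a
$\boldsymbol\mu_r$-gerbe over $C$, and let $H_M$ be an anticanonical
height. Suppose that the stable locus of $M$ has a $k$-point. For every
thin $Z\subset M(k)$, every $\eps>0$, and all large $B$,
$$\#\{x\in M(k)\setminus Z: H_M(x)\leq B\}\gg B^{1-\eps}.$$
If $M_{\kb}$ parametrizes bundles of degree prime to $r$, one may also
require $x$ to lie in a given non-empty open subset of
$\prod_{v\in S}M(k_v)$, with $S$ finite.
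\end{theorem}

Both results are unconditional. They concern only the lower bound: we
prove neither an upper bound nor Peyre's asymptotic formula, and we assume
that a rational point is given.

Here is the method. The given point is a twisted bundle $V$. We produce
other points by elementary transforms of $V$ along divisors $D$ in a
linear system of large degree $\ell$. This is the classical
parametrization of bundles by matrix divisors \cite{bgl}; the
corresponding construction for twisted bundles on a surface appears in
\cite[\S3.2.4]{lieblich}. There are about $T^{\ell-g+1}$ divisors of
height $T$, and each defines an order of covolume about $T^{\ell+g-1}$.
Roughly speaking, we make one elementary transform for each ideal class of
each order. This gives $T^{2\ell}$ bundles of height $T^{2\ell+O(1)}$,
where the $O(1)$ does not depend on $\ell$.

The difficulty is to show that these bundles are not isomorphic. An
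isomorphism produces a short vector in the dual of a certain lattice, so
we need that lattice to have nearly equal successive minima. We obtain
this by multiplying it by a bounded number of random prime ideals. The
potential function which controls this process is of the kind introduced
by Eskin, Margulis and Mozes \cite{emm,eskin-margulis}. Random products of
primes were used to equidistribute ideal lattices in \cite{dbdpw}, under
the Riemann hypothesis. We need only non-divergence, and for this a supply
of small primes of degree 1 suffices.

Section \ref{S:lattices} contains the results on heights and lattices,
which make no reference to moduli. In section \ref{S:curves} we describe
the space of elementary transforms and then count its points. Both
theorems are deduced in \ref{S:reduction}.

\section*{Notation}

Throughout, $k$ is a number field of degree $d_k$. Absolute values
$|\cdot|_v$ and norms $\|\cdot\|_v$ are normalized so that the product
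formula holds, and heights are multiplicative and relative to $k$.
Euclidean length is written $|\cdot|$, and $\cov$ denotes the covolume of
a lattice in its real span.

Every vector bundle $\ms F$ on a projective $k$-scheme is given an adelic
metric: continuous norms at all places, which come from an integral model
at almost all places. Two such metrics differ by bounded factors at
finitely many places. At a rational point $x$, the finite places determine
a lattice in $\ms F_x$, whose covolume is $\asymp H_{\det\ms F}(x)^{-1}$.

The letter $T$ denotes a parameter tending to infinity. Implied constants
may depend on anything which is fixed before $T$. We use Minkowski's
theorems on successive minima without comment, together with the fact that
a lattice whose last minimum is $\lambda$ has a basis of length
$\ll\lambda$.

\section{Heights and lattices}\label{S:lattices}

\subsection{Preliminaries: boundaries and common divisors}

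We will work on an open subset of a projective variety, and our points
will not be integral with respect to its complement. In this section we
show that being nearly integral is enough, and that it is easy to arrange.

\subsubsection{Heights near a boundary}

Let $Y$ be a reduced projective $k$-scheme, let $\sigma_1,\ldots,\sigma_s$
be sections of an invertible sheaf, and let $Y^\circ$ be the locus where
they do not all vanish.

\begin{defn}\label{D:defect}
The \emph{defect} of $y\in Y^\circ(k)$ is $G(y)=\prod_vG_v(y)$, where
$$G_v(y)=\max\bigl(1,\min_i\|\sigma_i(y)\|_v^{-1}\bigr).$$
\end{defn}

\begin{lem}\label{L:compare}
For $j=1,2$, let $f_j$ be a morphism from $Y^\circ$ to a projective
$k$-scheme carrying a vector bundle $\ms F_j$. Given a map
$\psi:f_1^*\ms F_1\to f_2^*\ms F_2$, there is a constant $A$ such that
$\prod_v\|\psi(y)\|_v\ll G(y)^A$ for $y\in Y^\circ(k)$.
\end{lem}
\begin{proof}
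Replace $Y$ by the closure of the graph of $(f_1,f_2)$ and blow up the
ideal generated by the $\sigma_i$. This does not change $Y^\circ$. Its
complement is now a Cartier divisor $E$, and $\O(E)$ has a metric in which
the canonical section has norm $\max_i\|\sigma_i\|_v$. For some $A$, the
map $\psi$ extends to $f_1^*\ms F_1\to f_2^*\ms F_2(AE)$. A map of bundles
on a projective scheme has bounded norm at each place, and norm at most 1
at almost all places.
\end{proof}

\subsubsection{Values of coprime polynomials}

Given a tuple $f=(f_1,\ldots,f_s)$ of polynomials over $k$, let $|f|_v$ be
the largest absolute value of a coefficient, and let $H(f)=\prod_v|f|_v$.
The following is a weak form of Ekedahl's sieve \cite{ekedahl} which is
uniform in $f$.

\begin{lem}\label{L:gcd}
Fix $h,d,s,A$ and $\delta>0$. There is an integer $Y$ such that the
following holds for large $T$. Suppose
$f_1,\ldots,f_s\in k[x_1,\ldots,x_h]$ have degree at most $d$, their
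common zero locus has codimension at least 2, and $H(f)\leq T^A$. Then
there is $x\in\{0,\ldots,Y\}^h$ with $f(x)\neq0$ and
$$\prod_{v\nmid\infty}\frac{|f|_v}{|f(x)|_v}\leq T^\delta.$$
\end{lem}
\begin{proof}
We specialize one variable at a time. Write $f^{(y)}$ for the result of
setting $x_1=y$, and put $\gamma_v(y)=|f|_v/|f^{(y)}|_v$. For $y\in\Z$ and
$v$ finite we have $\gamma_v(y)\geq1$.

Let $g_j\in k[x_1]$ be the coefficients of the $f_i$ as polynomials in the
other variables. They have no common zero, so $\sum u_jg_j=1$ for some
$u_j$ of bounded degree. Solving this linear system by Cramer's rule, we
find a non-zero minor $\Delta$, of bounded size $e$, and a solution with
$|u|_v\leq|f|_v^{e-1}/|\Delta|_v$ at all finite places. Hence
$$\gamma_v(y)\leq\beta_v:=|f|_v^e/|\Delta|_v\qquad(v\nmid\infty).$$
Since $\beta_v\gg1$ at the infinite places, the product formula gives
$\prod_{v\nmid\infty}\beta_v\ll T^{Ae}$.

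By Lagrange interpolation, for each finite $v$ there are at most $d$
integers $y\in[0,Y]$ with $\gamma_v(y)>|Y!|_v^{-d}$. Therefore
$$\prod_{y=0}^Y\prod_{v\nmid\infty}\gamma_v(y)\ll_YT^{Aed}.$$
Discard the $y$ for which the hyperplane $x_1=y$ contains a component of
the zero locus. By B\'ezout's theorem their number is bounded
independently of $Y$. If $Y$ is large, one of the remaining $y$ has
$\prod_{v\nmid\infty}\gamma_v(y)\leq T^{\delta/h}$. The zero locus of
$f^{(y)}$ again has codimension at least 2, and $H(f^{(y)})\ll_YH(f)$, so
we may repeat the argument.
\end{proof}

\subsection{The case of an order}

\subsubsection{Semistability}

Let $O$ be an order in a number field $L$ of degree $n$.

\begin{defn}
A \emph{normed $O$-lattice} is a finitely generated torsion free
$O$-module $\Lambda$, together with a positive definite Hermitian form on
$\Lambda\otimes_OL_w$ for each infinite place $w$ of $L$. We give
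$\Lambda\otimes\R$ the orthogonal sum of these forms. For a subspace
$U\subset\Lambda\otimes\Q$ we write $\cov(U)=\cov(U\cap\Lambda)$, and we
put
$$\mu(\Lambda)=\cov(\Lambda)^{1/\operatorname{rk}_\Z\Lambda}.$$
We call $\Lambda$ \emph{semistable} if
$\cov(U)\geq\mu(\Lambda)^{\dim_\Q U}$ for every $L$-subspace $U$.
\end{defn}

Only $L$-subspaces are tested here. For example, $O$ itself is semistable,
although its successive minima may be far apart.

\begin{para}\label{Par:HN}
For any two $\Q$-subspaces one has
\begin{equation}\label{E:submodular}
\cov(U\cap U')\cov(U+U')\leq\cov(U)\cov(U');
\end{equation}
see \cite[\S1]{grayson}. Applied to $L$-subspaces, this gives in the usual
way a Harder--Narasimhan filtration of $\Lambda$. Its graded pieces
$\Lambda_1,\ldots,\Lambda_u$, with the subquotient norms, are semistable
normed $O$-lattices with $\mu(\Lambda_1)<\cdots<\mu(\Lambda_u)$. Here
$\Lambda_1$ is a submodule and $\Lambda_u$ is a quotient. We write
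$\mu^+(\Lambda)=\mu(\Lambda_u)$, and we note that
$\mu(\Lambda_1)\leq\mu(\Lambda)$.

If $\mf a\subset O$ is an invertible ideal, we give $\mf a\Lambda$ the
norm of $\Lambda$. This operation commutes with passage to subquotients by
$L$-subspaces, and it multiplies $\mu$ by $\Nm(\mf a)^{1/n}$. In
particular it preserves semistability.
\end{para}

\subsubsection{Multiplying by random ideals}

\begin{situation}\label{Sit:primes}
Fix $n$, $r$, $A$ and $\eta>0$, and put $h=rn$, $\kappa=r+2$ and
$R=T^\eta$. Suppose that $\cov(O)\leq T^A$. Let $\mf P$ be a set of
invertible prime ideals of $O$, each with residue field $\F_p$ for some
prime $p\in[R,2R]$.
\end{situation}

\begin{prop}\label{P:balance}
In Situation \ref{Sit:primes}, fix an integer $m\geq n(Ar+1)/\eta$, and
let $T$ be large. Let $\Lambda$ be a normed $O$-lattice of rank at most
$r$. For all but $O(|\mf P|^{m-1})$ tuples in $\mf P^m$, with product
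$\mf a$, the lattice $\mf a\Lambda$ has a $\Z$-basis of length
$$\ll R^{\kappa h}\Nm(\mf a)^{1/n}\mu^+(\Lambda).$$
The implied constants depend only on $n,r,A,\eta,m$.
\end{prop}

The point is that multiplication by $\mf p$ imposes more than its share of
conditions on a subspace which is not an $L$-subspace. To exploit this for
all subspaces at once, we use a potential function in the manner of
\cite{emm,eskin-margulis}. For a $\Q$-subspace
$U\subset\Lambda\otimes\Q$ of dimension $i$ and codimension $i'$, let
$$\phi_\Lambda(U)=R^{-\kappa ii'}\frac{\mu(\Lambda)^i}{\cov(U)},
\qquad\phi(\Lambda)=\max_U\phi_\Lambda(U).$$
Taking $U=0$ shows that $\phi(\Lambda)\geq1$.

\begin{lem}\label{L:drift}
Suppose $\Lambda$ is semistable of rank at most $r$, and $T$ is large.
Then $\phi(\Lambda)\ll T^{Ar}$, and for all but $O(1)$ primes
$\mf p\in\mf P$,
$$\phi(\mf p\Lambda)\leq\max\bigl(1,R^{-1/n}\phi(\Lambda)\bigr).$$
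\end{lem}
\begin{proof}
Scale the norm so that $\mu(\Lambda)=1$. If $u\in\Lambda$ is non-zero, then
$$1\leq\cov(Lu\cap\Lambda)\leq\cov(Ou)\ll\cov(O)|u|^n.$$
Thus $|u|\gg T^{-A/n}$, which proves the first assertion.

Call $U$ \emph{critical} if $\phi_\Lambda(U)>R^{-\kappa}\phi(\Lambda)$.
Suppose that neither of $U,U'$ contains the other. Passing from $U,U'$ to
$U\cap U',U+U'$ decreases the sum of the two products $ii'$ by at least 2.
By \eqref{E:submodular},
$$\phi(\Lambda)^2\geq\phi_\Lambda(U\cap U')\phi_\Lambda(U+U')
\geq R^{2\kappa}\phi_\Lambda(U)\phi_\Lambda(U'),$$
so $U$ and $U'$ are not both critical. The critical subspaces therefore
form a chain, and there are at most $h+1$ of them.

For any $U$ and any $\mf p\in\mf P$ of norm $p$, we have
\begin{equation}\label{E:change}
\phi_{\mf p\Lambda}(U)=\phi_\Lambda(U)\,
\frac{p^{(\dim U)/n}}{[U\cap\Lambda:U\cap\mf p\Lambda]}.
\end{equation}
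If $U$ is not critical, this is at most
$(2R)^rR^{-\kappa}\phi(\Lambda)\leq R^{-1}\phi(\Lambda)$. If $U$ is an
$L$-subspace, it is at most 1, because $\mf p\Lambda$ is semistable.

It remains to treat a critical $U$ which is not an $L$-subspace. Let
$j=\dim_L LU$, so that $\dim U\leq jn-1$. Since $\cov(U)\leq R^\kappa$ and
non-zero vectors have length $\gg T^{-A/n}$, all successive minima of
$U\cap\Lambda$ are at most $T^{O(1)}$. Choose $L$-independent vectors
$u_1,\ldots,u_j\in U\cap\Lambda$ of length at most $T^{O(1)}$. The lattice
$\sum Ou_i$ has covolume at most $T^{O(1)}$, while
$\Lambda'=LU\cap\Lambda$ has covolume at least 1. Hence
$\Lambda'/\sum Ou_i$ has order at most $T^{O(1)}$, and its support contains
only $O(1)$ primes of $\mf P$. For any other $\mf p$, the $u_i$ span
$\Lambda'/\mf p\Lambda'$ over $O/\mf p$. As $O/\mf p=\F_p$, they generate
it as a group. The index in \eqref{E:change} is then $p^j$, and
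$\phi_{\mf p\Lambda}(U)\leq R^{-1/n}\phi_\Lambda(U)$.
\end{proof}

\begin{proof}[Proof of \ref{P:balance}]
Suppose first that $\Lambda$ is semistable. Applying \ref{L:drift} $m$
times, we find $\phi(\mf a\Lambda)=1$ for all but $O(|\mf P|^{m-1})$
tuples. Let $\lambda$ be the last successive minimum of $\mf a\Lambda$,
and let $U$ be a hyperplane spanned by vectors realizing the other minima.
Then $\cov(U\cap\mf a\Lambda)\ll\cov(\mf a\Lambda)/\lambda$, so the
inequality $\phi_{\mf a\Lambda}(U)\leq1$ gives
$\lambda\ll R^{\kappa h}\mu(\mf a\Lambda)$.

In general, apply this to each graded piece in \ref{Par:HN}. If a
primitive sublattice and the corresponding quotient both have bases of
length at most $\lambda$, then the second basis lifts to vectors of length
$\ll\lambda$. The result follows by induction on the filtration.
\end{proof}

\section{Curves and quadrics}\label{S:curves}

From now on, $C$ is a smooth projective geometrically connected curve of
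genus $g\geq2$ over $k$.

\subsection{Twisted bundles and elementary transforms}

\subsubsection{The moduli spaces}\label{S:moduli}

Let $\ms A$ be an Azumaya algebra of degree $r\geq2$ on $C$. By Tsen's
theorem $\ms A_{\kb}=\send(V)$ for a bundle $V$, and every right
$\ms A_{\kb}$-module has the form $V^\vee\otimes E$. We assume that $V$ is
stable.

\begin{defn}
A right $\ms A$-module, defined over an extension of $k$, is
\emph{admissible} if it is geometrically $V^\vee\otimes E$ with $E$ stable
of rank $r$ and $\det E\cong\det V$. We write $M_{\ms A}$ for the coarse
moduli space obtained by allowing $E$ to be semistable.
\end{defn}

By Morita equivalence, $M_{\ms A}$ is a moduli space of twisted sheaves. It
is a projective $k$-form of the space $\SU_C(r,\det V)$ of semistable
bundles with fixed determinant \cite[\S\S2.2.2, 2.3, 3.1]{lieblich}.

\begin{lem}\label{L:forms}
Each of the varieties $M$ and $X$ in the theorems of the introduction is
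isomorphic to some $M_{\ms A}$. In the case of $X$ we have $r=g=2$, and
$\deg V$ is odd.
\end{lem}
\begin{proof}
A stable $k$-point of $M$ is a twisted bundle $E_0$ over $\kb$ which is
isomorphic to its Galois conjugates. The isomorphisms are unique up to
scalars, so $\send(E_0)$ descends to an Azumaya algebra $\ms A$ on $C$. The
isomorphism $M_{\kb}\to(M_{\ms A})_{\kb}$ given by $E\mapsto\shom(E_0,E)$
is Galois equivariant.

Given $X$, let $C$ be the genus 2 curve parametrizing the families of
planes on the quadrics of the pencil. The planes of a family $c$ passing
through a point $x\in X$ form a conic, and these conics form a
Brauer--Severi scheme over $X\times C$. By Newstead's theorem
\cite{newstead} (see also \cite{ggl}), over $\kb$ this is the
projectivization of a bundle $\ms E$, and $x\mapsto\ms E_x$ identifies
$X_{\kb}$ with the moduli space of stable rank 2 bundles with a fixed
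determinant of odd degree. For $x_0\in X(k)$, the Brauer--Severi scheme
over $\{x_0\}\times C$ descends $\send(\ms E_{x_0})$ to an Azumaya algebra
$\ms A$. Any two choices of $\ms E$ differ by an element of
$\Pic(X_{\kb}\times C_{\kb})=\Pic X_{\kb}\times\Pic C_{\kb}$. Thus the
isomorphism $x\mapsto\shom(\ms E_{x_0},\ms E_x)$ does not depend on the
choice, and it descends to $k$.
\end{proof}

\begin{lem}\label{L:fine}
If $\deg V$ is prime to $r$, then every point of $M_{\ms A}$ over an
extension of $k$ is represented by an admissible module over that
extension.
\end{lem}
\begin{proof}
The obstruction to a universal module is a class in $\Br(M_{\ms A})$. It
vanishes over $\kb$, where there is a Poincar\'e bundle. The geometric
Picard group is $\Z$ with trivial Galois action \cite{drezet-narasimhan},
so the class comes from $\Br(k)$. It is 0 at the point $[\ms A]$, hence it
is 0.
\end{proof}

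If $r=g=2$ and $\deg V$ is even, then $M_{\ms A}$ is a form of $\P^3$
\cite{narasimhan-ramanan} with a rational point. Our theorem is then
classical \cite[\S3.4]{serre}, so we exclude this case.

\begin{hyp}\label{H:not P3}
Either $(r-1)(g-1)\geq2$ or $\deg V$ is prime to $r$. We write
$M=M_{\ms A}$.
\end{hyp}

\subsubsection{The space of elementary transforms}\label{S:Q}

Let $\ms L$ be an invertible sheaf on $C$ of degree $N>2g$, and put
$\ell=rN$. Let $P=|\ms L^r|\cong\P^{\ell-g}$, and let
$\ms D\subset P\times C$ be the universal divisor. We write $\pi$ for any
projection along $C$. On $P$ we have the bundles of algebras
$$\ms R=\pi_*\O_{\ms D},\qquad\ms B=\pi_*(\ms A|_{\ms D}).$$
Since $\O(\ms D)=\O(1)\boxtimes\ms L^r$, Riemann--Roch gives
$\det\pi_*(\ms N|_{\ms D})=\O(\deg\ms N-\ell-g+1)$ for any invertible
$\ms N$ on $C$. In particular,
\begin{equation}\label{E:det}
\det\ms R=\O(-\ell-g+1),\qquad\Nm_{\ms D/P}(\ms N)=\O(\deg\ms N).
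\end{equation}

\begin{defn}
Let $Q^c\to P$ parametrize the right $\ms B$-module quotients
$\ms B\to\ms W$ which are locally free of rank $r$ over $\ms R$. Let $Q$ be
the closure of $Q^c$ in the Grassmannian of rank $r\ell$ quotients of
$\ms B$. We keep the name $\ms W$ for the tautological quotient on $Q$, and
we put $\Pi=\det\ms W$.
\end{defn}

The scheme $Q^c$ is the Weil restriction of a Brauer--Severi scheme along
$\ms D\to P$. It is open in $Q$, and it is smooth and surjective over $P$,
with geometrically irreducible fibers of dimension $(r-1)\ell$. The
quotient $\ms W$ corresponds to a family of right ideals
$\ms I\subset\ms A$ on $Q^c\times C$, and $\ms A/\ms I$ is locally free of
rank $r$ on $\ms D$. At a geometric point over $D\in P$ we have
$\ms I=V^\vee\otimes K$, where $K\subset V$ and $V/K\cong\O_D$.

Let $Q^\circ\subset Q^c$ be the open set where $K$ is stable. The family of
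admissible modules $\ms I\otimes\ms L$ defines a morphism
$$\rho:Q^\circ\to M.$$

\begin{lem}\label{L:lift}
Let $\ms E$ be an admissible module over an extension $k'$ of $k$. The
fiber of $\rho$ over $[\ms E]$ is geometrically irreducible and has a
$k'$-point.
\end{lem}
\begin{proof}
The points of the fiber form an open subset of the projective space of
$\Hom_{\ms A}(\ms E\otimes\ms L^{-1},\ms A)$, so it suffices to see that
this subset is non-empty. Geometrically, the vector space is
$H^0(E^\vee\otimes V\otimes\ms L)$. This bundle is semistable of slope
$N>2g$, so its sections generate first order jets at every point. For each
$x\in C$, the sections whose determinant vanishes doubly at $x$ therefore
have codimension 2. The determinant of a general section thus has a reduced
divisor $D$, and its cokernel is $\O_D$.
\end{proof}

\begin{lem}\label{L:codim}
If $N$ is large, then $Q^c\setminus Q^\circ$ has codimension at least 2 in
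$Q^c$.
\end{lem}
\begin{proof}
We work over $\kb$. Note that $\dim Q^c=r\ell-g$. Suppose $K$ has a
subbundle $K_1$ of rank $0<j<r$ whose slope is at least that of $K$. Let
$V_1$ be its saturation in $V$, and put $V_2=V/V_1$ and $K_2=K/K_1$. Then
$V_i/K_i\cong\O_{D_i}$ with $D=D_1+D_2$. Let $\ell_i=\deg D_i$ and
$s=j\deg V-r\deg V_1>0$. The slope inequality says that
\begin{equation}\label{E:slope}
0\leq\ell_1\leq jN-s/r,\qquad\text{so}\qquad\ell_2\geq(r-j)N+s/r.
\end{equation}

Fix $V_1$. There are $j\ell_1$ parameters for $K_1$. The class of $D_2$ is
then determined, and $\ell_2>2g$, so there are $(r-j)\ell_2-g$ parameters
for $K_2$. Finally, $K$ varies in a torsor under $\Hom(K_2,V_1/K_1)$, which
has dimension $(r-j)\ell_1$. The total is $\dim Q^c-j\ell_2$.

By a theorem of Popa and Roth \cite[\S6]{popa-roth}, Quot schemes of a
fixed bundle on a curve have the expected dimension once the degree of the
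quotient is large. Thus there is $s_0$, depending only on $V$, such that
for $s\geq s_0$ the subbundles $V_1$ depend on at most $s-j(r-j)(g-1)$
parameters. For such $s$, the codimension of our locus is at least
$$j\ell_2-s+j(r-j)(g-1)\geq(r-j)(jN-s/r)+j(r-j)(g-1)\geq(r-1)(g-1).$$
The first inequality is strict if $\deg V$ is prime to $r$, since the slope
inequality is then strict. By \ref{H:not P3}, the codimension is at least
2. For $s<s_0$, the $V_1$ lie in a bounded family, and the codimension is
at least $N-O(1)$.
\end{proof}

\subsubsection{Heights and fibers}

Since $\Pi$ is ample over $P$, we may choose sections
$\sigma_1,\ldots,\sigma_s$ of some $\Pi^a(b)$, with $a\geq1$, whose common
zero locus is $Q\setminus Q^\circ$. Let $G$ be the resulting defect
(\ref{D:defect}). Also fix a non-zero regular differential $\omega$ on $C$.

\begin{prop}\label{P:height}
There is a constant $A$ such that, for $q\in Q^\circ(k)$ lying over
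$D\in P(k)$,
$$H_M(\rho(q))\ll G(q)^AH_\Pi(q)^2H(D)^{2\ell+2r(g-1)}.$$
\end{prop}
\begin{proof}
We use the description of the canonical sheaf by Drezet and Narasimhan
\cite{drezet-narasimhan}. If $F$ is a bundle of rank $r$ on $C_{\kb}$ with
$\chi(V\otimes F)=0$, then $\omega_M^{-1}$ pulls back to
$(\det\R\pi_*(\ms E\otimes F))^{-2}$ on the base of any family $\ms E$ of
stable bundles with determinant $\det V$. Take $F=V^\vee\otimes\ms N$ with
$\ms N$ invertible of degree $g-1$. On $Q^\circ_{\kb}$ we obtain
$$\rho^*\omega_M^{-1}
\cong\bigl(\det\R\pi_*(\ms I\otimes\ms L\otimes\ms N)\bigr)^{-2}
\cong\bigl(\det\pi_*(\ms A/\ms I\otimes\ms L\otimes\ms N)\bigr)^2
\cong\Pi^2\bigl(2r(N+g-1)\bigr),$$
the last step by \eqref{E:det}. Now apply \ref{L:compare} over a finite
extension of $k$ on which this isomorphism is defined.
\end{proof}

\begin{prop}\label{P:collision}
There is a constant $A$ with the following property. Let
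$q\neq q'\in Q^\circ(k)$ lie over $D,D'$, and suppose that
$\rho(q)=\rho(q')$ and that $\omega$ has no zero on $D$. Then there is a
non-zero linear form $\xi$ on $\ms W_q$ with
$$\prod_v\|\xi\|_v\ll\bigl(G(q)G(q')\bigr)^A\bigl(H(D')/H(D)\bigr)^{1/r}.$$
\end{prop}
\begin{proof}
Let $Y^\circ=(Q^\circ\times_MQ^\circ)_{\mathrm{red}}$, and use subscripts
for pullbacks from the two factors. The families $\ms I_1$ and $\ms I_2$
have isomorphic simple geometric fibers. Hence
$\ms J=\pi_*\shom_{\ms A}(\ms I_1,\ms I_2)$ is invertible, its formation
commutes with base change, and $\ms J\otimes\ms I_1\cong\ms I_2$. As an
$\O$-module, $\ms I$ has rank $r^2$ and determinant
$\det\ms A\otimes\O(-r\ms D)$. It follows that
$$\ms J^{r^2}\cong\O(r)\boxtimes\O(-r).$$

Since $\ms A(-\ms D_1)\subset\ms I_1$, a local section of $\ms J$ is left
multiplication by a section $\beta$ of $\ms A(\ms D_1)$. The linear form
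$$\xi(\beta):\alpha\longmapsto
\Res_{\ms D_1}\bigl(\Trd(\beta\alpha)\,\omega\bigr)$$
on $\ms B_1$ factors through $\ms W_1$, because $\beta\ms I_1\subset\ms A$.
This defines a map $\xi:\ms J\to\ms W_1^\vee$.

Let $\beta$ be a basis of $\ms J$ at $(q,q')$. The trace and residue
pairings are perfect, and $\omega$ is a unit along $D$. So if
$\xi(\beta)=0$, then $\beta$ has no pole. In that case
$\beta\in H^0(C,\ms A)=k$ and $q=q'$. Therefore $\xi(\beta)\neq0$. The
bound follows from \ref{L:compare}, applied to
$$\xi^{\otimes r^2}:\O(r)\boxtimes\O(-r)\to(\ms W_1^\vee)^{\otimes r^2}$$
on the closure of $Y^\circ$ in $Q\times Q$, with the sections
$\sigma_i\boxtimes\sigma_j$.
\end{proof}

\subsection{Twisted bundles of bounded height}

\subsubsection{Reduction to elementary transforms}\label{S:reduction}

We first state the counting result and deduce the theorems of the
introduction from it. Its proof occupies the rest of the paper.

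Fix an effective divisor $\Sigma$ on $C$, containing the zeros of $\omega$,
such that $\ms A(\Sigma)$ is generated as an $\O_C$-module by global
sections $\alpha_1,\ldots,\alpha_z$. Put
$$c=2r(g-1)+2r\deg\Sigma+5.$$
It is essential that $c$ does not depend on $\ms L$.

\begin{thm}\label{T:count}
Suppose $N$ is large enough for \ref{L:codim}. Let $S$ be a finite set of
places, and let $U_v\subset Q^\circ(k_v)$ be open and non-empty for
$v\in S$. For every large $T$ there is a set
$\Xi\subset Q^\circ(k)\cap\prod_{v\in S}U_v$ such that
\begin{enumerate}
\item $H_M(\rho(q))\leq T^{2\ell+c}$ for all $q\in\Xi$;
\item $\#\Xi\geq T^{2\ell-1}$;
\item $\rho$ is injective on $\Xi$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of the theorems of the introduction]
By \ref{L:forms} we may work with $M_{\ms A}$. Choose $\ms L$ with $N$ so
large that $(2\ell-1)/(2\ell+c)>1-\eps$. By \ref{L:lift}, the map $\rho$ is
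dominant with geometrically irreducible generic fiber, so $\rho^{-1}(Z)$ is
thin in $Q^\circ(k)$. Given a thin set and a finite set of places, there is
a disjoint finite set of places at which the thin set is not dense
\cite[Theorem 3.5.3]{serre}. We can therefore avoid $\rho^{-1}(Z)$ by
imposing open conditions at finitely many places outside $S$. In the
coprime case, \ref{L:fine} and \ref{L:lift} show that
$Q^\circ(k_v)\to M(k_v)$ is surjective, so the conditions at $S$ pull back
to non-empty open conditions as well. Now apply \ref{T:count} with
$T^{2\ell+c}=B$. For the threefold $X$ we have $\omega_X^{-1}=\O(2)$, which
accounts for the exponent 2.
\end{proof}

\subsubsection{Preparation at the bad places}\label{S:bad}

By \ref{L:codim}, the complement $P_0$ of the image of $Q^\circ\to P$ is
closed of codimension at least 2. Moreover, over the complement of some
proper closed subset $P_1\subset P$, the locus $Q^c\setminus Q^\circ$ has
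codimension at least 2 in every fiber.

Since $Q^\circ(k)\neq\emptyset$ by \ref{L:lift}, we are free to enlarge
$S$. We take it to consist of the infinite places and all places above a
finite set of rational primes, and we make it large enough that the
following hold.
\begin{enumerate}
\item The curve $C$ is smooth over the $S$-integers and $\ms A$ is Azumaya
there. The objects of \ref{S:Q}, the isomorphisms \eqref{E:det} for
$\ms N=\O(\Sigma)$, the $\alpha_i$ and the $\sigma_i$ all spread out, and
the models define the metrics outside $S$.
\item On the models, the locus where the $\sigma_i$ do not all vanish lies
in $Q^c$ and maps onto $P\setminus P_0$.
\item Let $\theta_v$ be the proportion of vectors modulo $v$ which lie in
the affine cone over $P_0$, including its vertex. Then
$\sum_{v\notin S}\theta_v<1/(12\ell)$.
\end{enumerate}
The last condition can be met because $\theta_v\ll\Nm(v)^{-2}$.

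\begin{para}\label{Par:local}
Let $v\in S$. As $Q^\circ$ is smooth and irreducible, there is a point
$q_v\in U_v$ whose divisor $D_v$ is reduced and disjoint from $\Sigma$. Let
$L^0_v=\ms R_{D_v}$, an \'etale $k_v$-algebra. The point $q_v$ splits
$\ms B_{D_v}$. We may thus identify $\ms B_{D_v}$ with $\Mat_r(L^0_v)$ in
such a way that $q_v$ is the quotient $\alpha\mapsto e^0\alpha$, where
$e^0$ is the row vector $(1,0,\ldots,0)$.

The scheme of isomorphisms from $(\ms R,\ms B)$ to
$(L_v^0,\Mat_r(L_v^0))$ is smooth over the locus of reduced divisors. By
the implicit function theorem, our identification extends continuously over
a compact neighborhood $\Omega_v\subset P(k_v)$ of $D_v$. Shrink $\Omega_v$
so that its members avoid $\Sigma$. Shrinking it further, we find a compact
neighborhood $K_v\subset(L_v^0)^r$ of $e^0$ such that the quotient
$\alpha\mapsto e\alpha$ of $\ms B_D$ lies in $U_v$ for all $D\in\Omega_v$
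and $e\in K_v$. At the finite places we take $K_v$ to be the class of $e^0$
modulo $J$ in the standard lattice over the maximal order. Here $J$ is a
fixed integer, divisible by exactly the primes below $S$.

By compactness, the standard norms on $L_v^0$ and $\Mat_r(L_v^0)$ are
equivalent to the metrics of $\ms R$ and $\ms B$, uniformly on $\Omega_v$.
Similarly, on $\Omega_v\times K_v$ the standard norm on $(L_v^0)^r$ is
uniformly equivalent to the metric of $\ms W$, and $G_v$ is bounded.
\end{para}

\subsubsection{Choosing the divisor}

Put
$$n=\ell d_k,\quad h=rn,\quad\kappa=r+2,\quad\eta=\frac1{\kappa h^2},
\quad R=T^\eta.$$
Suppose that $D\in P(k)$ is an integral divisor which lies in every
$\Omega_v$. Then $L=\ms R_D$ is a number field of degree $n$. Let
$O\subset L$ be the order which is maximal above $S$ and is given by the
model of $\ms R$ elsewhere. By \eqref{E:det} and \ref{Par:local},
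\begin{equation}\label{E:disc}
\cov(O)\asymp H(D)^{\ell+g-1}.
\end{equation}

\begin{lem}\label{L:divisors}
There are $\gg T^{\ell-g+1}$ divisors $D\in P(k)\cap\prod_{v\in S}\Omega_v$
such that
\begin{enumerate}
\item $D$ is integral, $D\notin P_1$, and $H(D)\asymp T$;
\item $D$ does not reduce into $P_0$ at any $v\notin S$;
\item $O$ has a set $\mf P$ of $\gg R/\log R$ primes as in
\ref{Sit:primes}.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a coordinate vector for each $D_v$, integral if $v$ is finite, and a
small ball around it which avoids 0 and maps into $\Omega_v$. Consider the
vectors $F\in\O_k^{\ell-g+1}$ which lie in these balls at the finite places
of $S$, and in their dilates by $T^{1/d_k}$ at the infinite places. There
are $\asymp T^{\ell-g+1}$ of them.

Ekedahl's sieve \cite{ekedahl}, \cite[\S3]{bbl} says that the vectors which
reduce into a fixed subscheme of codimension at least 2 modulo some prime
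of norm greater than $y$ have upper density tending to 0 as $y\to\infty$.
With the Chinese remainder theorem and \ref{S:bad}(3), it shows that for
large $T$ the proportion of our $F$ which reduce into the cone over $P_0$
at some $v\notin S$ is less than $1/(12\ell)$. The other $F$ are primitive
outside $S$. Their divisors therefore have height $\asymp T$, and each
divisor arises $O(1)$ times.

As $\ms D$ is geometrically irreducible, the $F$ whose divisor is not
integral or lies in $P_1$ form a thin set. By Cohen's theorem
\cite[\S3.4]{serre}, they have proportion $o(1)$.

There are $\gg R/\log R$ places $v$ of $k$ whose norm is a prime
$p\in[R,2R]$. By the Lang--Weil estimate for $\ms D$, which has degree
$\ell$ over $P$, a proportion at least $1/(2\ell)$ of $P(\F_p)$ consists of
reduced divisors with an $\F_p$-point. Since $R\leq T^{1/2}$, our vectors
are equidistributed modulo each such $v$, and a proportion at least
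$1/(3\ell)$ of them have a reduction of this kind. By averaging, a
proportion at least $1/(6\ell)$ of the $F$ have such a reduction for at
least $1/(6\ell)$ of the places $v$. At each of these places $O$ is \'etale
over $\O_k$, and it has an invertible prime with residue field $\F_p$.
Since $1/(6\ell)>1/(12\ell)$, the lemma follows.
\end{proof}

\subsubsection{Choosing the transform}\label{S:transform}

Fix $D$ as in \ref{L:divisors}. All estimates below are uniform in $D$.

\begin{para}
The central simple $L$-algebra $\ms B_D$ is split above $S$ by
\ref{Par:local}. For $v\notin S$, the model of $\ms B$ is an Azumaya
algebra over $O_v$. This ring is a product of complete local rings with
finite residue fields, so the algebra is isomorphic to $\Mat_r(O_v)$. By
the Albert--Brauer--Hasse--Noether theorem, $\ms B_D\cong\Mat_r(L)$. Let
$W\cong L^r$ be its simple right module.

For $v\notin S$, choose a free $O_v$-lattice $\Lambda_v\subset W_v$ whose
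endomorphism ring is the model of $\ms B$, taking the standard lattice for
almost all $v$. For $v\in S$, choose an isomorphism of modules
$W_v\cong(L^0_v)^r$ and use the standard lattice or Hermitian form. This
defines a locally free normed $O$-lattice $\Lambda\subset W$. Let
$B=\End_O(\Lambda)$, acting on the right.
\end{para}

\begin{lem}\label{L:nearly semistable}
$\mu^+(\Lambda)\ll T^{(\deg\Sigma)/n}\mu(\Lambda)$.
\end{lem}
\begin{proof}
Let $\mf d\subset O$ be the invertible ideal generated outside $S$ by a
local equation of $\Sigma$, and above $S$ by a large fixed power of $J$. By
\eqref{E:det}, the norm of the canonical section of $\O(\Sigma)$ is a form
of degree $\deg\Sigma$ on $P$, so $\Nm(\mf d)\ll T^{\deg\Sigma}$. The
$\alpha_i$ span $\ms B_D$ over $L$. They map $\Lambda$ into
$\mf d^{-1}\Lambda$, and they have bounded operator norms on $W\otimes\R$.

In the notation of \ref{Par:HN}, some $\alpha_i$ thus induces a non-zero
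$O$-linear map $\Lambda_1\to\mf d^{-1}\Lambda_u$ of bounded norm. Its
coimage is a quotient of the semistable lattice $\Lambda_1$, so it has
$\mu\leq\mu(\Lambda_1)$. Its image lies in the semistable lattice
$\mf d^{-1}\Lambda_u$, so it has
$\mu\geq\Nm(\mf d)^{-1/n}\mu(\Lambda_u)$. Hence
$\mu(\Lambda_u)\ll\Nm(\mf d)^{1/n}\mu(\Lambda_1)$, and
$\mu(\Lambda_1)\leq\mu(\Lambda)$.
\end{proof}

\begin{para}\label{Par:t}
By \eqref{E:disc} we may fix $m$, independently of $T$, which is large
enough for \ref{P:balance} and satisfies $R^m\geq\cov(O)^{n+1}$. Put
$$\lambda=T^{(\deg\Sigma)/n}R^{\kappa h+m/n}\mu(\Lambda),\qquad
t=T^{1/h}\lambda.$$
By \ref{P:balance} and \ref{L:nearly semistable}, there are
$\gg(R/\log R)^m$ ideals $\mf a$, each a product of $m$ primes of $\mf P$,
such that $\mf a\Lambda$ has a basis $e_1,\ldots,e_h$ of length
$\ll\lambda$. Call these ideals \emph{good}. They have
$\Nm(\mf a)\asymp R^m$, and our choice of $\eta$ gives
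\begin{equation}\label{E:volume}
t^h/\cov(\mf a\Lambda)\asymp T^{r\deg\Sigma+2}.
\end{equation}

A non-zero $e\in W$ defines a point $q(e)\in Q^c(k)$, namely the quotient
$\ms B_D\to W$ given by $\alpha\mapsto e\alpha$. We use this map to
identify $\ms W_{q(e)}$ with $W$. Two vectors define the same point if and
only if they differ by an element of $L^\times$.
\end{para}

\begin{prop}\label{P:vector}
Fix $\delta>0$ and let $T$ be large. For each good $\mf a$ there is a
vector $e\in\mf a\Lambda$ such that
\begin{enumerate}
\item $e\in K_v$ for finite $v\in S$, and $t^{-1}e\in K_v$ for infinite
$v$;
\item $q(e)\in Q^\circ(k)$ and $G(q(e))\ll T^\delta$;
\item $[\mf a\Lambda:eB]\leq T^\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
The lattices $\mf a\Lambda$ and $\Lambda$ agree above $S$. Choose
$e_0\in\mf a\Lambda$ congruent to $e^0$ modulo $J$ and within distance
$O(\lambda)$ of $te^0\in W\otimes\R$. Since $\lambda/t\to0$, the vector
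$$e(x)=e_0+J\textstyle\sum_ix_ie_i$$
satisfies (1) for all $x$ in any fixed bounded subset of $\Z^h$, once $T$
is large. We will choose $x$ using \ref{L:gcd}.

Regard $W$ as an affine space over $k$. On the open set of module
generators, $f_i(e)=\sigma_i(q(e))$ is a regular function with values in
the line
$$E=(\textstyle\det_kW)^a\otimes\O(b)_D.$$
The non-generators have codimension $r\geq2$, so $f_i$ is a polynomial. It
is homogeneous of degree $ar\ell$. The map $e\mapsto q(e)$ is smooth and
surjective onto the fiber of $Q^c$ over $D$. As $D\notin P_1$, the common
zeros of the $f_i$ have codimension at least 2.

Give $E$ the adelic norm induced by the normed lattice $\mf a\Lambda$ and
the metric of $\O(1)$. For $v\notin S$, the preceding argument applies
over $\O_{k,v}$ to the affine space $(\mf a\Lambda)_v$, and it shows that
the $f_i$ have integral coefficients. They are not all zero modulo $v$,
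because $D$ does not reduce into $P_0$. The model of $\ms W$ at $q(e)$ is
the lattice $eB_v$, so
\begin{equation}\label{E:gcd}
\max_i\|f_i(e)\|_v=G_v(q(e))^{-1}\,[(\mf a\Lambda)_v:eB_v]^{-a}
\qquad(v\notin S)
\end{equation}
whenever $q(e)\in Q^\circ(k)$. For $v\in S$, the $f_i$ are bounded on
$K_v$, so their coefficients in the standard coordinates on $(L_v^0)^r$
are bounded.

Now consider $F_i(x)=f_i(e(x))$. The linear map
$\Z^h\otimes k\to W$ defined by the $Je_i$ is surjective, and so is its
analogue over the residue field of each $v\notin S$. Hence the common
zeros of the $F_i$ have codimension at least 2, and the largest norm of a
coefficient is 1 at each $v\notin S$. The product of the corresponding
quantities over $v\in S$ is $\ll t^{ah}$. A basis vector of $E$ has
$\prod_v\|\cdot\|_v\asymp\cov(\mf a\Lambda)^aH(D)^{-b}$. Using it to regard
the $F_i$ as polynomials over $k$, we obtain
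$$H(F)\ll\bigl(t^h/\cov(\mf a\Lambda)\bigr)^aH(D)^b\leq T^{O(1)}$$
from \eqref{E:volume}. By \ref{L:gcd}, there is a bounded $x$ with
$F(x)\neq0$ and
$$\prod_{v\notin S}\max_i\|f_i(e(x))\|_v\geq T^{-\delta}.$$
Statements (2) and (3) follow from \eqref{E:gcd}, since at the places of
$S$ the defect is bounded and the index is 1.
\end{proof}

\subsubsection{Counting}

\begin{proof}[Proof of \ref{T:count}]
Let $A\geq1$ be a constant which works in both \ref{P:height} and
\ref{P:collision}, and fix $\delta>0$ with
$$(2A+n)\delta<1/h.$$
For each $D$ in \ref{L:divisors} and each good $\mf a$, choose
$e=e_{D,\mf a}$ by \ref{P:vector}. Let $\Xi$ be the set of resulting points
$q(e)$. They lie in $\prod U_v$ by \ref{P:vector}(1) and \ref{Par:local}.
Up to bounded factors, the metric on $\ms W_{q(e)}=W$ is given by the
lattice $eB$ and the Euclidean norm $|\cdot|/t$.

We first bound the height. By \eqref{E:volume},
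$$H_\Pi(q(e))\asymp t^h/\cov(eB)\leq t^h/\cov(\mf a\Lambda)
\ll T^{r\deg\Sigma+2}.$$
Since $A\delta<1$, statement (1) follows from \ref{P:height}.

Next we count $\Xi$. Fix $D$ and $\mf a$, and let $\iota=[\mf a\Lambda:eB]$.
Suppose that $\mf a'$ gives the same point, so that $e_{D,\mf a'}=ue$ with
$u\in L^\times$. By \ref{P:vector}(1), all conjugates of $u$ are bounded.
Moreover,
$$\iota u\,\mf a\Lambda\subset ueB\subset\mf a'\Lambda.$$
As $\Lambda$ is locally free, this gives
$\iota u\,\mf a\subset\mf a'\subset O$. The lattice $\mf a^{-1}$ has a
non-zero vector of length $\ll(\cov(O)/R^m)^{1/n}$. The lattice $O$ has a
basis of length $\ll\cov(O)$, because its non-zero vectors have length
$\gg1$. Multiplying these and using $R^m\geq\cov(O)^{n+1}$, we see that all
successive minima of $\mf a^{-1}$ are $\ll1$. The number of possible
$u\in\iota^{-1}\mf a^{-1}$ is therefore
$$\ll\cov(\iota^{-1}\mf a^{-1})^{-1}\ll T^{n\delta}R^m/\cov(O).$$
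For each $u$, the ideal $\iota u\,\mf a$ has norm at most $T^{O(1)}$. It
lies in only $O(1)$ primes of $\mf P$, so there are $O(1)$ possibilities
for $\mf a'$. Using \ref{Par:t}, \eqref{E:disc} and \ref{L:divisors}, we
conclude that
$$\#\Xi\gg T^{\ell-g+1}\cdot\frac{T^{\ell+g-1}}{T^{n\delta}(\log T)^m},$$
which proves (2).

Finally, suppose that distinct points $q=q(e)$ and $q'$ of $\Xi$ have the
same image in $M$. Their divisors have height $\asymp T$ and avoid
$\Sigma$. By \ref{P:collision}, there is a non-zero $k$-linear form $\xi$
on $W=\ms W_q$ with $\prod_v\|\xi\|_v\ll T^{2A\delta}$. Choose a member
$e_i$ of the short basis of $\mf a\Lambda$ with $\xi(e_i)\neq0$. The vector
$\iota e_i$ lies in $eB$, and
$|\iota e_i|/t\ll T^\delta\lambda/t=T^{\delta-1/h}$. By the product
formula,
$$1=\prod_v|\xi(\iota e_i)|_v\ll T^{2A\delta}\,T^{d_k(\delta-1/h)}.$$
The exponent is negative, so this is impossible for large $T$. This proves
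(3).
\end{proof}

\end{document}
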